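\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ep}{\epsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{On the structure of unitary representations of noncompact affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible unitary representation of the loop group of a noncompact simple Lie group with nonzero central charge is induced from a proper subgroup at every point of the circle. No condition on the energy is assumed. We deduce that the currents never belong to a conformal net, and for $\widehat{sl(2,\R)}$ we find the exact growth condition on the two-point function under which unitary representations exist. We also show that the Hermitian forms of Frenkel and Zeitlin are indefinite for all values of their parameters.
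\end{abstract}
\maketitle

\section{Introduction}

Induction from proper subgroups produces most unitary representations of a real simple Lie group $G$, and the hardest part of the theory concerns those which it misses. For the central extension of the loop group of $G$ there is a rich theory when $G$ is compact \cite{ps}. When $G$ is noncompact, the known structure theorems assume a highest weight or positivity of the energy, and these assumptions force the central charge, or level, to vanish \cite{jk}, \cite{cp}, \cite{jn}. The continuous tensor products of \cite{vgg} also have level zero, and the energy representation \cite{ah} needs an invariant positive form on the Lie algebra.

Frenkel and Zeitlin \cite{fz} proposed that $\widehat{sl(2,\R)}$ has a continuous series of unitary representations of nonzero level. They expected it to form a braided tensor category equivalent to that of the modular double \cite{pt}; see also \cite{zeit}. They constructed modules with Hermitian forms by renormalizing free field correlators, and asked for which parameters these forms are positive.

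In this paper we study all unitary representations of nonzero level at once. We show that each of them contains a commuting family of observables $\gamma(u)$, $u\in S^1$, on which the loops act pointwise. For $sl(2,\R)$ these observables take values in the projective plane $\mathbb{P}(sl(2,\R))$. An irreducible representation is therefore induced at each point from the Borel subgroup, from the rotation subgroup, or from the normalizer of the diagonal subgroup. For a general noncompact $G$ it is induced at each point from a proper algebraic subgroup (Theorem 4.1). Thus a realization on functionals of a commutative field, which is an ansatz in \cite{fz}, is forced by unitarity. There is a companion result for currents on any closed manifold: an irreducible representation is either induced at some point or extends to continuous currents (Theorem 4.3). To our knowledge, no such statements were known without conditions on the spectrum.

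Three consequences at nonzero level are collected in Theorem 4.2. The restriction of an irreducible representation to the constant loops is a multiple of the regular representation with a central character. For $sl(2,\R)$, matrix coefficients are bounded by the Harish-Chandra function evaluated at any point of the loop. Finally, the algebra generated by the currents in an interval is never a factor, and the currents cannot belong to a conformal net. Hence the construction of the tensor product that works for compact groups \cite{was} is not available.

We also determine how far the currents must be from having dimension one. Let $a_n$ be positive and nondecreasing. A unitary representation of $\widehat{sl(2,\R)}$ of level $k\neq0$, with a vector $v\ne0$ on which all modes satisfy $\|Y_{\pm n}v\|^2=O(a_n)$, exists if and only if
\[
\sum_n 1/a_n<\infty
\]
(Theorems 5.1 and 5.2). The rate $a_n=n$ of the compact theory is impossible, and so is $n\log n$, whereas $n\log^{1+\delta}n$ occurs for every $\delta>0$. These theorems concern representations that integrate to the group. The modules of \cite{fz} are not known to integrate, so we treat them by a separate calculation, which answers the question of \cite{fz} in the negative (Proposition 5.1). We make no claim about tensor categories of nonunitary modules.

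The proof is a semiclassical limit. We attach Laplace operators to a test function which is uniformly small but may oscillate arbitrarily fast. Their logarithms almost commute, with a bound independent of the oscillation. The limit gives a random quadratic form on the Lie algebra, whose law cannot be invariant by an argument of Furstenberg \cite{fur}. For finite-dimensional groups, related limits appear in the wave front sets of \cite{howe} and the limit states of \cite{nv}. The passage from $\gamma(u)$ to the growth condition follows the idea of Mermin--Wagner and Coleman \cite{mw}, \cite{col}.

The article is organized as follows. Section 2 contains the definitions and the finite-dimensional facts that we need. In Section 3 we prove the estimates for the Laplace operators and pass to the limit. Section 4 contains the structure theorems. Section 5 treats the growth of the two-point function and the modules of \cite{fz}.

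\section{Current groups and measures on projective spaces}

\noindent{\bf 2.1. Definitions.} Let $\g$ be a noncompact simple real Lie algebra with Killing form $(\cdot,\cdot)$. Let $G$ be the corresponding simply connected group and $\bar G=\Ad\,G$. Let $X$ be a closed manifold and $\cG$ the identity component of $C^\infty(X,G)$. We fix a real number $k$, the level, and require $k=0$ unless $X=S^1=\R/2\pi\mathbb{Z}$.

The Lie algebra $\hat\g=C^\infty(X,\g)\oplus\R\mathbf{c}$ has the pointwise bracket with the additional central term $k\,\omega(Y,Z)\mathbf{c}$, where
\[
\omega(Y,Z)=\int_{S^1}(Y,dZ).
\]
The group $\cG$ acts on it by
\[
\widehat{\Ad}(g)Z=\Ad(g)Z-k\int_{S^1}(g^{-1}dg,Z)\,\mathbf{c}.
\]

A \emph{unitary representation of level $k$} consists of unitary operators $U(g)$, $g\in\cG$, and skew-adjoint operators $J(Z)$, $Z\in\hat\g$, on a separable Hilbert space $\cH\neq0$, with the following properties.

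\begin{itemize}
\item[(R1)] $U$ is a continuous projective representation, $e^{J(Z)}$ is a scalar multiple of $U(\exp Z)$, and $J(Z+s\mathbf{c})=J(Z)+is$. For $k=0$ we take $U$ to be an ordinary representation, with $e^{J(Z)}=U(\exp Z)$ for $Z\in C^\infty(X,\g)$.
\item[(R2)] $U(g)J(Z)U(g)^{-1}=J(\widehat{\Ad}(g)Z)$.
\item[(R3)] The space $\mathcal D$ of vectors $v$ for which $Z\mapsto J(Z)v$ is everywhere defined, linear and continuous is dense.
\end{itemize}

\noindent These conditions hold for the smooth unitary representations of the central extension in the usual sense. We need only one derivative.

Let $M$ be a standard Borel $\bar G$-space and $x\in X$. A projection-valued measure $E$ on $M$ is \emph{covariant at $x$} if
\begin{equation}\label{cov}
U(g)E(A)U(g)^{-1}=E(g(x)A)\qquad\text{for all }g\in\cG .
\end{equation}
If such a measure exists for $M=\bar G/H$, with $H$ a proper closed subgroup, we say that $U$ is \emph{induced from $H$ at $x$}. This is Mackey's criterion \cite{mac} for induction from the subgroup $\{g:\Ad\,g(x)\in H\}$, and we take it as the definition.\\

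\noindent{\bf 2.2. The space of quadratic forms.} Consider the nonzero pairs $(s,S)$, where $s\ge0$ and $S$ is a positive semidefinite quadratic form on $\g$. Modulo positive scalars they form a compact $\bar G$-invariant subset $\cP$ of $\mathbb{P}(\R\oplus S^2\g^*)$. Put $o=(1,0)$. Let $\cM$ be the compact space of probability measures on $\cP$, and let $\cM^*=\cM\setminus\{\delta_o\}$.

We use the following result of Moore and Zimmer \cite[Section 3.2]{zim}. Let $\bar G$ act on a real projective space through a finite-dimensional representation. Then its orbits in the space of probability measures are locally closed, so they are separated by countably many invariant Borel sets. Moreover, each stabilizer is \emph{algebraic}, that is, the intersection of $\bar G$ with a real algebraic group.\\

\noindent{\bf Proposition 2.1.} {\it i) The group $\bar G$ has no fixed points in $\cM^*$.

\noindent ii) For $\g=sl(2,\R)$ there are equivariant Borel maps
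$\cM^*\to\mathrm{Prob}(\R\mathbb{P}^1)\to\mathbb{P}(\g)$.}\\

\noindent{\bf Proof.} i) This is the argument of \cite{fur}. Under a unipotent one-parameter subgroup, every point of a projective space converges to a fixed point. By Poincar\'e recurrence, an invariant probability measure is carried by the fixed points. Finitely many such subgroups generate $\bar G$, so a $\bar G$-invariant measure is carried by the fixed points of $\bar G$. At such a point $S$ is invariant, because $\bar G$ has no characters. The kernel of $S$ is then an ideal. Since $\g$ has no invariant inner product, $S=0$.

ii) For $\xi\in\R^2$ let $N_\xi\in\g$ be the nilpotent map $\eta\mapsto\det(\xi,\eta)\xi$. These elements span $\g$. Hence for $S\neq0$ the function $p(\xi)=S(N_\xi)$ is a nonzero nonnegative quartic. If $p$ has zeros in $\R\mathbb{P}^1$, assign to $(s,S)$ the uniform measure on them. Otherwise assign the normalization of $p^{-1/2}|\xi_1d\xi_2-\xi_2d\xi_1|$. Averaging over the normalized restriction of $\nu\in\cM^*$ to $\cP\setminus\{o\}$ gives the first map.

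A line in $\g$ is determined by its fixed points in the closed hyperbolic plane. These are one interior point, one boundary point, or two boundary points. If a probability measure on $\R\mathbb{P}^1$ has atoms of mass at least $1/2$, send it to the set of these atoms. Otherwise send it to its conformal barycenter \cite{de}. \hfill$\blacksquare$

\section{Laplace operators of a small test function}

\noindent{\bf 3.1. A family of currents.} Fix $x\in X$ and coordinates $t_1,\dots,t_d$ centered at $x$. Let $\ep>0$ be small. Let $f$ be a real smooth function with $|f|\le\ep/2$, supported in the cube $|t_i|<\ep/2$. \emph{Nothing is assumed about the derivatives of $f$, and the constants $C$ and $O(\cdot)$ in this section do not depend on $f$ or $\ep$.}

Put $t_0=f$. For a multi-index $\alpha\in\mathbb{Z}_{\ge0}^{d+1}$ set
\[
\varphi_\alpha=b_\alpha\, f\cdot(t/\ep)^\alpha,\qquad b_\alpha=\prod_{i=0}^d(1+\alpha_i)^{-2}.
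\]
Thus $\varphi_0=f$. For fixed $f$, the functions $\varphi_\alpha$ decay exponentially with $|\alpha|$ in every $C^r$-norm. With $e=(1,0,\dots,0)$ we have
\begin{align}
&t^\beta\varphi_\alpha=\ep^{|\beta|}\frac{b_\alpha}{b_{\alpha+\beta}}\,\varphi_{\alpha+\beta},
&&\frac{b_\alpha}{b_{\alpha+\beta}}\le b_\beta^{-1}\le4^{|\beta|},\label{shift}\\
&\varphi_\alpha\varphi_\beta=\ep\,c_{\alpha\beta}\,\varphi_{\alpha+\beta+e},
&&\sup_\gamma\sum_{\alpha+\beta=\gamma}c_{\alpha\beta}\le C,\label{prod}
\end{align}
where $c_{\alpha\beta}=b_\alpha b_\beta/b_{\alpha+\beta+e}$. The last bound follows from $\sum_{i+j=n}(1+i)^{-2}(1+j)^{-2}\le C(1+n)^{-2}$.

On the circle we also have
\begin{equation}\label{cent}
\Big|\int\varphi_\alpha\,d\varphi_\beta\Big|\le\ep^2\,|\alpha+\beta|\,2^{-|\alpha+\beta|}.
\end{equation}
Indeed, integration by parts removes the derivative of $f$:
\[
\int f^it_1^{m}\,d(f^jt_1^{n})=\frac{in-jm}{i+j}\int f^{i+j}t_1^{m+n-1}dt_1\qquad(i,j\ge1).
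\]
This is the reason for working with a single function $f$.

Consider the real Hilbert space $\mathfrak{H}=\R\oplus\ell^2(\mathbb{Z}^{d+1}_{\ge0};\g)$ and the continuous map
\[
\iota:\mathfrak{H}\to\hat\g,\qquad \iota(s,(Y_\alpha))=s\mathbf{c}+\sum_\alpha\varphi_\alpha Y_\alpha .
\]
A bounded operator $A$ on $\mathfrak H$ \emph{lifts} an operator $a$ on $\hat\g$ if $\iota A=a\iota$.

Let $\cQ$ be the space of $v\in\cH$ for which the map $\nabla v:\xi\mapsto J(\iota\xi)v$ is defined on all of $\mathfrak H$, linear and Hilbert--Schmidt. It contains $\mathcal D$. If $A$ lifts $\widehat{\Ad}(g)$, then by (R2) the operator $U(g)^{-1}$ preserves $\cQ$ and
\begin{equation}\label{nabla}
\nabla(U(g)^{-1}v)=U(g)^{-1}\circ\nabla v\circ A .
\end{equation}

Let $q=\sum_aY_a\otimes Y_a$ be a positive definite element of $S^2\g$, where $(Y_a)$ is a basis of $\g$. Enumerate the currents $\varphi_\alpha Y_a$ as $Z_1,Z_2,\dots$, and put
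\[
\cE_q(v)=\|v\|^2+\sum_j\|J(Z_j)v\|^2,\qquad v\in\cQ .
\]
This is the squared Hilbert--Schmidt norm of $\nabla v$ for the inner product on $\mathfrak H$ in which $(Y_a)$ is orthonormal. The form $\cE_q$ is closed because the operators $J(Z)$ are closed. Any two such forms are comparable, with constants depending only on the two tensors. For a second tensor $q'$ we denote the corresponding currents by $Z'_l$.\\

\noindent{\bf Proposition 3.1.} {\it i) Each $\ad Z_j$ has a lift $A_j$, and for $v\in\cQ$
\[
\sum_{j,l}\|J([Z_j,Z'_l])v\|^2+\sum_l\Big(\sum_j\|J([Z_j,[Z_j,Z'_l]])v\|\Big)^2\le C\ep^2\cE_q(v).
\]
ii) Let $g\in\cG$ be real analytic near $x$, and put $h=\Ad\,g(x)$. For small $\ep$ we have $U(g)\cQ=\cQ$ and $\cE_q(U(g)^{-1}v)=(1+O(\ep))\,\cE_{hq}(v)$.}\\

\noindent{\bf Proof.} i) Let $Z_j=\varphi_\alpha Y_a$. We define $A_j$ as the sum of two terms. The first is the weighted shift given by \eqref{prod}, tensored with $\ad Y_a$; its norm is $O(\ep)$. The second is the central term, whose norm is $O(\ep^2(1+|\alpha|)2^{-|\alpha|})$ by \eqref{cent}. The bound for the first sum follows directly from \eqref{prod} and \eqref{cent}.

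The square of the shift has the weights
\[
\ep^2b_\alpha^2b_\beta/b_{2\alpha+\beta+2e}\le\ep^2b_\alpha^2/b_{2\alpha+2e}\le C\ep^2b_\alpha .
\]
Since $\sum b_\alpha<\infty$, we get $\sum_j\|A_j^2\|\le C\ep^2$. By Minkowski's inequality the second sum is at most $C(\sum_j\|\nabla v\circ A_j^2\|_{HS})^2\le C\ep^4\cE_q(v)$.

ii) Expand $\Ad(g)$ in a power series in $t_1,\dots,t_d$. By \eqref{shift}, the nonconstant terms lift to an operator of norm $O(\ep)$. The central component of $\widehat{\Ad}(g)(\varphi_\alpha Y_a)$ is $O(\ep^22^{-|\alpha|})$. So $\widehat{\Ad}(g)$ has a lift of the form $(1\oplus h)+O(\ep)$. The same applies to $g^{-1}$, and the claim follows from \eqref{nabla}. \hfill$\blacksquare$\\

\noindent{\bf 3.2. The logarithms almost commute.} Let $\Delta_q\ge1$ be the self-adjoint operator of the form $\cE_q$. Fix a reference tensor $q_0$, write $\Delta=\Delta_{q_0}$, and put
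\[
L_q=\log\Delta_q-\log\Delta,\qquad R_q=\Delta^{-1/2}\Delta_q\Delta^{-1/2}.
\]
The second product is understood in the sense of forms. We repeatedly use the following consequence of the operator monotonicity of the logarithm.

\medskip
\noindent(M) {\it If two strictly positive closed forms have the same domain and their ratio lies in $[e^{-a},e^a]$, then the logarithms of their operators differ by an operator of norm at most $a$.}
\medskip

\noindent In particular, $L_q$, $R_q$ and $R_q^{-1}$ are bounded uniformly in $f$ and $\ep$.\\

\noindent{\bf Proposition 3.2.} {\it For $v\in\cQ$ and $\tau\in\R$ we have $\cE_{q'}(\Delta_q^{i\tau}v)\le e^{C\ep|\tau|}\,\cE_{q'}(v)$.}\\

\noindent{\bf Proof.} The operator $e^{sA_j}$ lifts $\widehat{\Ad}(\exp sZ_j)$. For $v,w\in\cQ$ and $Z\in\iota\mathfrak H$, condition (R2) gives
\[
\<e^{-sJ(Z_j)}w,J(Z)v\>=-\<J(e^{s\,\ad Z_j}Z)w,e^{sJ(Z_j)}v\>.
\]
All vectors here are differentiable in $s$. Therefore
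\begin{equation}\label{weak}
\<J(Z)w,J(Z_j)v\>=\<J(Z_j)w,J(Z)v\>+\<w,J([Z_j,Z])v\>.
\end{equation}

Fix $l$ and write $J_l=J(Z'_l)$. By \eqref{nabla}, the sesquilinear form $\cE_q(e^{sJ_l}w,e^{sJ_l}v)$ is analytic in $s$ as a bounded form on $\cQ$. Its derivative at $s=0$ is
\begin{align*}
\dot\cE_l(w,v)&=\sum_j\<J(Z_j)w,J([Z_j,Z'_l])v\>+\sum_j\<J([Z_j,Z'_l])w,J(Z_j)v\>\\
&=2\sum_j\<J(Z_j)w,J([Z_j,Z'_l])v\>+\sum_j\<w,J([Z_j,[Z_j,Z'_l]])v\>,
\end{align*}
where we used \eqref{weak}. In the last line the index $l$ occurs only on the side of $v$. Define $K_l$ by $\dot\cE_l(w,v)=\<\Delta_q^{1/2}w,K_l\Delta_q^{1/2}v\>$. The Cauchy--Schwarz inequality and Proposition 3.1 i) give
\begin{equation}\label{column}
\sum_l\|K_lv\|^2\le C\ep^2\|v\|^2\qquad(v\in\cH).
\end{equation}

Put $\Delta(s)=e^{-sJ_l}\Delta_qe^{sJ_l}$ and $r_\lambda=\Delta_q^{1/2}(\Delta_q+\lambda)^{-1}$. Then $\Delta(s)=\Delta_q^{1/2}(1+sK_l+O(s^2))\Delta_q^{1/2}$. Consequently
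\[
(\Delta_q+\lambda)^{-1}-(\Delta(s)+\lambda)^{-1}=r_\lambda\big(sK_l+O(s^2)\big)r_\lambda ,
\]
with an error uniform in $\lambda\ge0$. Since $\int_0^\infty r_\lambda^2\,d\lambda=1$, integration over $\lambda$ gives
\[
\log\Delta(s)-\log\Delta_q=sB_l+O(s^2),\qquad B_l=\int_0^\infty r_\lambda K_lr_\lambda\,d\lambda .
\]
By the same identity for $r_\lambda$ and Cauchy--Schwarz, the family $(B_l)$ also satisfies \eqref{column}.

By Duhamel's formula, $\Delta(s)^{i\tau}=e^{-sJ_l}\Delta_q^{i\tau}e^{sJ_l}$ is norm differentiable at $s=0$. So $\Delta_q^{i\tau}$ preserves the domain of $J_l$, and
\[
[\Delta_q^{i\tau},J_l]=i\int_0^\tau\Delta_q^{i\tau'}B_l\,\Delta_q^{i(\tau-\tau')}d\tau' .
\]
The operator $\Delta_q^{i\tau}$ also preserves $\cQ$, the domain of $\Delta_q^{1/2}$. Taking the $\ell^2$-norm over $l$, we obtain
\[
\cE_{q'}(\Delta_q^{i\tau}v)^{1/2}\le\cE_{q'}(v)^{1/2}+C\ep|\tau|\,\|v\|.
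\]
It remains to use $\|v\|^2\le\cE_{q'}(v)$. \hfill$\blacksquare$\\

\noindent{\bf Proposition 3.3.} {\it The following estimates hold in operator norm.

\noindent i) $[L_q,L_{q'}]=O(\ep)$.

\noindent ii) $L_q=\log R_q+O(\ep)$.

\noindent iii) $U(g)L_qU(g)^{-1}=L_{hq}-L_{hq_0}+O(\ep)$, for $g$ and $h$ as in Proposition 3.1 ii).}\\

\noindent{\bf Proof.} i) Apply Proposition 3.2 with both signs of $\tau$, and then (M). We find that conjugation by $\Delta_q^{i\tau}$ changes each of $\log\Delta_{q'}$ and $\log\Delta$ by $O(\ep|\tau|)$. So it changes $L_{q'}$ by $O(\ep|\tau|)$, and hence $[\log\Delta_q,L_{q'}]=O(\ep)$. Subtract the same estimate with $q_0$ in place of $q$.

ii) By Proposition 3.2, conjugation by $\Delta^{i\tau}$ changes $R_q$ by $O(\ep|\tau|)$. The same holds for $\log R_q$, because $R_q^{\pm1}$ are uniformly bounded. Consider the entire function
\[
B(z)=\pi^{-1/2}\int_\R e^{-(\tau+iz)^2}\Delta^{i\tau}(\log R_q)\Delta^{-i\tau}d\tau .
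\]
It satisfies $B(i\tau)=\Delta^{i\tau}B(0)\Delta^{-i\tau}$, and $B(z)=\log R_q+O(\ep)$ for $|z|\le1$.

Let $\tilde\Delta=\exp(\log\Delta+B(0))$. For imaginary $z$ the function $W(z)=\tilde\Delta^z\Delta^{-z}$ solves $W'=WB$, $W(0)=1$. Therefore it extends to an entire function with invertible values, and $W(1/2)=R_q^{1/2}+O(\ep)$. By analytic continuation $\tilde\Delta^{1/2}=W(1/2)\Delta^{1/2}$, with equality of domains. So the form of $\tilde\Delta$ is $(1+O(\ep))\cE_q$. Now (M) gives $L_q=B(0)+O(\ep)$.

iii) This follows from Proposition 3.1 ii) and (M). \hfill$\blacksquare$\\

\noindent{\bf 3.3. The limit.} Call a sequence of real smooth functions $f_n$ \emph{admissible at $x$} if $f_n(x)=0$, $\sup|f_n|\to0$, and the supports shrink to $x$. Let $\mathcal N_m$ be the von Neumann algebra generated by the operators $U(\exp Z)$, where $Z(x)=0$ and $Z$ is supported in $\bigcup_{n\ge m}\operatorname{supp}f_n$. We fix a free ultrafilter $\mathcal U$ on the positive integers.\\

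\noindent{\bf Theorem 3.1.} {\it For every admissible sequence there is a projection-valued measure $E$ on $\cM$ which is covariant at $x$, takes values in $\bigcap_m\mathcal N_m$, and satisfies
\begin{equation}\label{triv}
\lim_{\mathcal U}\|e^{J(f_nY)}v-v\|=0\qquad\text{for all }Y\in\g,\ \ v\in E(\{\delta_o\})\cH .
\end{equation}}

\noindent{\bf Proof.} Apply the construction above to $f_n$, with $\ep_n\to0$. We work in the $C^*$-algebra of bounded sequences of operators modulo those tending to zero in norm. By Proposition 3.3 i) and ii), the sequences $R_q$ commute in this algebra.

We have $R_q=\Delta^{-1}+\sum_aR(Y_a)$, where $R(Y)$ is the positive operator with
\[
\<v,R(Y)v\>=\sum_\alpha\|J(\varphi_\alpha Y)\Delta^{-1/2}v\|^2 .
\]
It depends quadratically on $Y$. The operators $\Delta^{-1}$ and $R(Y)$ are fixed linear combinations of the $R_q$. So a character of the algebra generated by the $R_q$ sends them to a pair $(s,S)\in\cP$ with $s+S(q_0)=1$. This gives a unital $*$-homomorphism $\Psi$ on $C(\cP)$ such that
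\[
\Psi(\ell_q)=R_q,\qquad \ell_q(s,S)=\frac{s+S(q)}{s+S(q_0)} .
\]
The functions $\ell_q$ generate $C(\cP)$, and $\ell_q\circ h^{-1}=\ell_{hq}/\ell_{hq_0}$. By Proposition 3.3 ii) and iii),
\[
U(g)\Psi(F)U(g)^{-1}=\Psi(F\circ g(x)^{-1})
\]
whenever $g$ is analytic near $x$.

Let $\Phi(F)$ be the weak limit of $\Psi(F)$ along $\mathcal U$. The map $\Phi$ is unital and positive and satisfies the same identity. The identity for $\Phi$ extends to all $g\in\cG$ by continuity, since functions that are polynomial near $x$ are dense in $C^\infty(X)$.

For $n\ge m$, the unitary operators commuting with $\mathcal N_m$ preserve $\cQ$ and all the forms $\cE_q$. Hence $\Phi(F)\in\mathcal N_m$ for every $m$. By covariance, $\Phi(F)$ also commutes with $\mathcal N_m$. So the operators $\Phi(F)$ commute with each other.

Composing $\Phi$ with a character of the $C^*$-algebra that they generate gives a point of $\cM$. Thus they have a unique joint spectral measure $E$ on $\cM$, with $\Phi(F)=\int\nu(F)\,dE(\nu)$. It takes values in $\bigcap_m\mathcal N_m$, and it is covariant by uniqueness.

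Finally, let $v\in E(\{\delta_o\})\cH$. Taking $F=s/(s+S(q_0))$, we get $\lim_{\mathcal U}\<v,\Delta^{-1}v\>=\|v\|^2$. For some $c>0$ independent of $n$ we have $\Delta\ge1+c|J(f_nY)|^2$. Therefore
\[
\lim_{\mathcal U}\<v,(1+c|J(f_nY)|^2)^{-1}v\>=\|v\|^2,
\]
and \eqref{triv} follows from the spectral theorem. \hfill$\blacksquare$

\section{The structure of unitary representations}

\noindent{\bf 4.1. Nonzero level.} Let $X=S^1$. For an open interval $I$, let $\mathcal A(I)$ be the von Neumann algebra generated by the operators $e^{J(Z)}$ with $Z$ supported in $I$.\\

\noindent{\bf Theorem 4.1.} {\it Let $U$ be a unitary representation of level $k\neq0$.

\noindent i) For every $u\in S^1$ there is a projection-valued measure $E_u$ on $\cM^*$ which is covariant at $u$. It takes values in $\mathcal A(I)$ for every interval $I$ with left endpoint $u$. The measures $E_u$ commute with each other.

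\noindent ii) If $U$ is irreducible, then at every point it is induced from a proper algebraic subgroup of $\bar G$.

\noindent iii) For $\g=sl(2,\R)$, statement i) holds with $\mathbb{P}(\g)$ in place of $\cM^*$. If $U$ is irreducible, then at every point it is induced from the Borel subgroup, from the rotation subgroup, or from the normalizer of the diagonal subgroup.}\\

\noindent{\bf Proof.} i) Choose $Y\in\g$ with $(Y,Y)\neq0$. Choose $f_n,f'_n$ supported in $(u,u+1/n)$ and bounded by $1/n$, such that
\[
k\,(Y,Y)\int f_n\,df'_n=\pi .
\]
One can take suitable multiples of $\chi\cos Nt$ and $\chi\sin Nt$, where $\chi$ is a bump function and $N$ is large. By (R2), the operators $e^{J(f_nY)}$ and $e^{J(f'_nY)}$ anticommute.

Let $E$ and $E'$ be the measures given by Theorem 3.1 for these two sequences. Their values lie in $\mathcal A(I)$ for every $I$ with left endpoint $u$, and by \eqref{cov} they commute with $\mathcal A(I)$. In particular, $E$ and $E'$ commute.

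Suppose that $v$ lies in the range of $E(\{\delta_o\})E'(\{\delta_o\})$. By \eqref{triv}, it is asymptotically fixed by two anticommuting unitary operators. Hence $v=0$. So the image $E_u$ of the joint measure under $(\nu,\nu')\mapsto(\nu+\nu')/2$ is carried by $\cM^*$.

For $u'\neq u$, the values of $E_{u'}$ lie in the algebra of an interval not containing $u$. They commute with $E_u$ by \eqref{cov}.

ii) The value of $E_u$ on an invariant Borel set commutes with $U$, so it is $0$ or $1$. Countably many such sets separate the orbits. Therefore $E_u$ is carried by a single orbit. The stabilizer is algebraic by Section 2.2 and proper by Proposition 2.1 i).

iii) Push $E_u$ forward by the maps of Proposition 2.1 ii). The space $\mathbb{P}(\g)$ has three orbits, with the stabilizers listed. \hfill$\blacksquare$\\

The observables $\gamma(u)$ of the introduction are the measures $E_u$. Their joint distribution in a faithful normal state is a measure on the space of maps from the circle to $\cM^*$, or to $\mathbb{P}(\g)$. By \eqref{cov} it is quasi-invariant under the pointwise action of the loop group.\\

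\noindent{\bf 4.2. Consequences.} By Bargmann's theorem, the restriction of $U$ to the constant loops lifts to a unitary representation of $G$. For $\g=sl(2,\R)$, let $K\subset G$ be the group of rotations and $m$ the $K$-invariant probability measure on $\R\mathbb{P}^1$. The Harish-Chandra function is
\[
\Xi(h)=\int\big(d(h_*m)/dm\big)^{1/2}dm .
\]

\noindent{\bf Theorem 4.2.} {\it Let $U$ be a unitary representation of level $k\neq0$.

\noindent i) No algebra $\mathcal A(I)$ is a factor, and $\bigcap_{I\ni u}\mathcal A(I)\neq\mathbb{C}$ for every $u$. In particular, there is no locally normal representation of a conformal net $\mathcal B$ on $\cH$ with $\mathcal A(I)\subset\mathcal B(I)$ for all $I$.

\noindent ii) The restriction of $U$ to $G$ is induced from the center of $G$. If $U$ is irreducible, the center acts by a character $\chi$, and the restriction is a multiple of $\mathrm{Ind}_{Z(G)}^G\chi$.

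\noindent iii) For $\g=sl(2,\R)$, any two $K$-eigenvectors $v,w$ satisfy
\[
|\<w,U(g)v\>|\le\|v\|\,\|w\|\,\min_{u\in S^1}\Xi(g(u))\qquad(g\in\cG).
\]}

\noindent{\bf Proof.} i) The measure $E_u$ is not scalar, since otherwise it would be concentrated at a fixed point of $\cM^*$. Its values lie in $\mathcal A(I)$ for all $I\ni u$. They lie in the center of $\mathcal A(I)$ when $u$ is the left endpoint of $I$. In a conformal net, on the other hand, $\bigcap_{I\ni u}\mathcal B(I)=\mathbb{C}$, by Haag duality and irreducibility \cite{gf}.

ii) Take $r=\dim G+1$ distinct points of the circle, and let $E$ be the joint measure on $(\cM^*)^r$. Evaluation at these points maps $\cG$ onto $\bar G^r$. So the measure class of $E$ is invariant under $\bar G^r$.

We claim that for any proper closed subgroups $H_1,\dots,H_r$ of $\bar G$, the intersection $\bigcap h_iH_ih_i^{-1}$ is trivial for almost all $(h_i)$. Indeed, $\bar G$ acts faithfully and analytically on each $\bar G/H_i$. So every nontrivial element, and every nontrivial one-parameter subgroup, has a null set of fixed points there. Hence almost surely the dimension of the intersection drops at each step until it is zero. The intersection is then countable, and one more step makes it trivial.

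By Fubini's theorem and quasi-invariance, the diagonal action of $\bar G$ is free $E$-almost everywhere. Its orbits are countably separated, by the result of Section 2.2 applied to product measures and the Segre embedding. So the free part has a Borel cross-section \cite[Appendix A]{zim}, and hence an equivariant Borel map to $\bar G=G/Z(G)$. Mackey's imprimitivity theorem \cite{mac} gives the first claim. The second follows because $Z(G)$ commutes with $U$, by (R2).

iii) Push $E_u$ forward to $\mathrm{Prob}(\R\mathbb{P}^1)$, and put $M_u(A)=\int\nu(A)\,dE_u(\nu)$. This is a positive operator-valued probability measure on $\R\mathbb{P}^1$ which satisfies \eqref{cov}. For a $K$-eigenvector $v$, the measure $\<v,M_u(\cdot)v\>$ is $K$-invariant, so it equals $\|v\|^2m$. By Cauchy--Schwarz,
\[
|\<w,M_u(A)U(g)v\>|^2\le\|v\|^2\|w\|^2\,m(A)\,(g(u)_*m)(A).
\]
So the density of the measure $\<w,M_u(\cdot)U(g)v\>$ is bounded in absolute value by $\|v\|\|w\|(d(g(u)_*m)/dm)^{1/2}$. Integrating gives the claim. \hfill$\blacksquare$\\

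Part iii) is a loop analogue of the bound for tempered representations in \cite{chh}.\\

\noindent{\bf 4.3. Currents on an arbitrary manifold.} The central charge entered the proof of Theorem 4.1 only to rule out continuity in the uniform topology. At level zero this is the only alternative to induction.\\

\noindent{\bf Theorem 4.3.} {\it Let $X$ be a closed manifold and $U$ an irreducible unitary representation of $\cG$ of level zero. Then either $U$ is induced at some point from a proper algebraic subgroup, or $U$ extends continuously to the identity component of $C(X,G)$.}\\

\noindent{\bf Proof.} Suppose that $U$ is not induced in this way at any point, and fix $x\in X$. As in Theorem 4.1 ii), every measure given by Theorem 3.1 is carried by one orbit, which must now be $\{\delta_o\}$. Applying \eqref{triv} to all subsequences, we see that $e^{J(f_nY)}\to1$ strongly for every admissible sequence.

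Fix a left-invariant distance on $G$. For a neighborhood $O$ of $x$, let $B_\delta(O)$ be the set of $g\in\cG$ which are supported in $O$, satisfy $g(x)=1$, and are uniformly $\delta$-close to $1$. For small $\delta$, each such $g$ is a product $\prod_a\exp(f_aY_a)$, where the $f_a$ are $O(\delta)$ and vanish wherever $g=1$. Fix a unit vector $v$. It follows that for some $O$ and $\delta$ we have $\|U(g)v-v\|\le1/2$ for all $g\in B_\delta(O)$.

Keep this $O$, and let $\mathcal C$ be the intersection over $\delta>0$ of the weakly closed convex hulls of $U(B_\delta(O))$. It is a weakly compact convex semigroup of contractions, and it is normalized by $U(\cG)$. The element of least norm in $\mathcal Cv$ is nonzero and fixed by $\mathcal C$. The fixed space of $\mathcal C$ is $U$-invariant, so irreducibility gives $\mathcal C=\{1\}$. Thus $U(g_n)\to1$ whenever $g_n\in B_{\delta_n}(O)$ and $\delta_n\to0$.

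Now let $f_n\to0$ uniformly with supports in $O$. Subtracting $f_n(x)$ times a fixed bump function equal to $1$ at $x$, we get $e^{J(f_nY)}\to1$. A finite partition of unity removes the restriction on the supports. By the product decomposition above, $U$ is continuous in the uniform topology. It therefore extends to the closure of $\cG$ in $C(X,G)$. \hfill$\blacksquare$

\section{The growth of the two-point function}

\noindent{\bf 5.1. The necessary condition.} In this section $X=S^1$. For $Y\in\g$ we define the modes $Y_n=J(Y\cos nu)+iJ(Y\sin nu)$.\\

\noindent{\bf Theorem 5.1.} {\it Let $U$ be a unitary representation of level $k\neq0$. For every nonzero $v\in\mathcal D$ and every nonzero nilpotent $Y\in\g$,
\[
\sum_{n\ge1}\frac{1}{1+\|Y_nv\|^2+\|Y_{-n}v\|^2}<\infty .
\]}

\noindent{\bf Proof.} By the Jacobson--Morozov theorem, $Y$ lies in a subalgebra $sl(2,\R)$. The Killing form does not vanish on it, so we may assume that $\g=sl(2,\R)$.

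Fix $u$, and let $\nu=\<v,M_u(\cdot)v\>$, with $M_u$ as in the proof of Theorem 4.2. The measure class of $M_u$ is $G$-invariant, so $\nu$ is absolutely continuous. Hence $\nu$ is not invariant under $e^{tY}$, and there is a smooth function $F$ on $\R\mathbb{P}^1$ with $\int YF\,d\nu\neq0$. For real $f\in C^\infty(S^1)$, covariance gives
\[
\<e^{tJ(fY)}v,M_u(F)e^{tJ(fY)}v\>=\int F(e^{tf(u)Y}\xi)\,d\nu(\xi).
\]
Differentiating at $t=0$, we obtain $|f(u)|\le N\|J(fY)v\|$ for all $f$, with $N$ depending on $u$.

The set $A_N$ of points where this inequality holds with a given integer $N$ is closed. These sets cover the circle, so one of them has positive length. Apply the inequality at $u\in A_N$ to $f(u')=\sum_{n=1}^Mc_n\cos n(u'-u)$, and integrate over $u$. By Parseval's identity,
\[
|A_N|\Big(\sum_{n=1}^Mc_n\Big)^2\le\frac{\pi N^2}{2}\sum_{n=1}^Mc_n^2\big(\|Y_nv\|^2+\|Y_{-n}v\|^2\big).
\]
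Take for $c_n$ the terms of the series in the statement. Then $\sum_{n\le M}c_n\le\pi N^2/(2|A_N|)$ for all $M$. \hfill$\blacksquare$\\

\noindent{\bf 5.2. Construction of representations with prescribed growth.} Representations of loop groups built from Wiener measure appear in \cite{mm} for compact groups and in \cite{zeit} for the $ax+b$-group. Wiener measure gives growth of order $n^2$. To reach the threshold of Theorem 5.1, we use a random walk indexed by the dyadic points of the circle.\\

\noindent{\bf Theorem 5.2.} {\it Let $\g=sl(2,\R)$ and $k\in\R$. Let $a_n$ be positive and nondecreasing, with $\sum1/a_n<\infty$. Then there is a unitary representation of level $k$ with a nonzero vector $v\in\mathcal D$ such that $\|Y_{\pm n}v\|^2=O(a_n)$ for all $Y\in\g$.}\\

\noindent{\bf Proof.} Let $\g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, with its standard Euclidean norm. The map $e(\xi)=\exp\xi_{\mathfrak k}\exp\xi_{\mathfrak p}$ is a diffeomorphism from $\g$ to $G$. Call a function or differential form on a power of $G$ \emph{moderate} if, in these coordinates, its coefficients and all their derivatives grow at most exponentially. Invariant forms are moderate. Moderate forms are preserved by pullback under the group operations and by the radial homotopy operator of the Poincar\'e lemma.

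Let $\Sigma$ be the group of four automorphisms generated by conjugation with $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. It acts orthogonally on $\g$ without nonzero fixed vectors, and it commutes with $e$.

\smallskip
\emph{Step 1: the measure.} Put $\sigma_j^2=\sum_{i\ge0}2^{-|i-j|/2}\,2^i/a_{2^i}$. Then
\begin{equation}\label{sigma}
\sum_j\sigma_j^2<\infty,\qquad \sigma_j^{-2}\le2^{|i-j|/2}\,2^{-i}a_{2^i}\quad\text{for all }i,j .
\end{equation}
Let $V_j\subset S^1$ be the subgroup of order $2^j$, and let $V=\bigcup V_j$. A point $y\in V_j\setminus V_{j-1}$ has \emph{generation} $j$ and two neighbors $y^\pm=y\pm2\pi2^{-j}$ in $V_{j-1}$. The point $0$ has generation $0$.

Take independent standard Gaussian vectors $\xi_y\in\g$, and set
\[
\phi_0=e(\sigma_0\xi_0),\qquad\phi_y=\phi_{y^-}\,e(\sigma_j\xi_y)\quad\text{for $y$ of generation }j\ge1 .
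\]
Let $\mu$ be the law of $\phi$ on $G^V$. The loop group acts on $G^V$ by left multiplication. We denote by $\tilde Z$ the vector field of a loop $Z$ in $\g$. For $j\ge1$ let $o_j(Z)$ be the maximum of $|Z(y)-Z(y')|$ over adjacent points of $V_j$, and put $o_0(Z)=|Z(0)|$.

Every moderate function of $\phi_y$ has expectation bounded uniformly in $y$. To see this, smooth the function $e^{p\,d(1,\cdot)}$ by a right convolution, where $d$ is a left-invariant Riemannian distance. The result $W$ has left-invariant derivatives of size $O(W)$. Since $\xi$ has mean zero, Taylor's formula gives
\[
\mathbb{E}\,W(h\,e(\sigma_j\xi))\le(1+C\sigma_j^2)W(h).
\]
The product defining $\phi_y$ has at most one factor of each generation, so \eqref{sigma} bounds $\mathbb{E}W(\phi_y)$. For large $p$, $W$ dominates any given moderate function.

Let $\psi_j^2$ be the density of $e(\sigma_j\xi)$ with respect to Haar measure. It is positive, and the right-invariant derivative of $\psi_j$ along $Y\in\g$ has $L^2$-norm at most $C|Y|/\sigma_j$.

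Under $g_*\mu$, the conditional law of $\phi_{y^-}^{-1}\phi_y$ given the earlier generations is the left translate of $\psi_j^2$ by $\phi_{y^-}^{-1}g(y)g(y^-)^{-1}\phi_{y^-}$. Its Hellinger distance from $\psi_j^2$ is therefore $O(\sigma_j^{-1}2^{-j}\|\Ad\,\phi_{y^-}^{-1}\|)$. The sum of the squares of these distances has $\mu$-expectation $O(\sum_j2^{-j}\sigma_j^{-2})$, which is finite by \eqref{sigma}.

We now use the Kabanov--Liptser--Shiryaev criterion \cite[Chapter VII, \S6]{shir}. It says that for two laws $\mu,\mu'$ of a sequence with equivalent finite-dimensional distributions, $\mu\ll\mu'$ if this sum is finite $\mu$-almost surely. Applying it to $g$ and $g^{-1}$, we conclude that $\mu$ is quasi-invariant.

Let $s_N(Z)$ be the logarithmic derivative along $\tilde Z$ of the density of $\phi|_{V_N}$. It is a sum of martingale differences, one for each point. So it converges in $L^2(\mu)$ to a limit $s(Z)$, and
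\begin{equation}\label{score}
\|s(Z)\|^2\le C\sum_j2^j\sigma_j^{-2}o_j(Z)^2 .
\end{equation}

\smallskip
\emph{Step 2: a primitive of the cocycle.} We use the Polyakov--Wiegmann identity \cite{pw}. Put $\theta_y=d\phi_y\,\phi_y^{-1}$ and $\phi_{yz}=\phi_y^{-1}\phi_z$. Let $\eta=\frac1{12}(\theta,[\theta,\theta])$ be the Cartan $3$-form, and let $\varpi$ be its radial primitive. Since
\begin{equation}\label{incr}
d\phi_{yz}\,\phi_{yz}^{-1}=\Ad(\phi_y^{-1})(\theta_z-\theta_y),
\end{equation}
we have $\phi_{yz}^*\eta=\phi_z^*\eta-\phi_y^*\eta+\frac12d(\theta_y,\theta_z)$. So the form
\[
\lambda_{yz}=\tfrac12(\theta_y,\theta_z)-\phi_{yz}^*\varpi
\]
satisfies $d\lambda_{yz}=\phi_y^*\eta-\phi_z^*\eta$.

The combination $\lambda_{xy}+\lambda_{yz}-\lambda_{xz}$ is therefore closed. It is the pullback, under $(h_1,h_2)=(\phi_{xy},\phi_{yz})$, of the form
\[
\tfrac12(h_1^{-1}dh_1,dh_2\,h_2^{-1})-h_1^*\varpi-h_2^*\varpi+(h_1h_2)^*\varpi
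\]
on $G^2$. Let $\zeta$ be the radial primitive of this closed form. It is moderate and $\Sigma$-invariant. Put
\[
\zeta_y=(\phi_{y^-y},\phi_{yy^+})^*\zeta,\qquad A_N=\sum_{y\in V_N\setminus\{0\}}\zeta_y .
\]
The sum for $dA_N$ telescopes, and $\lambda_{00}=0$. Hence
\begin{equation}\label{curv}
dA_N=\sum_{y\in V_N}\lambda_{y,\;y+2\pi2^{-N}} .
\end{equation}

Evaluate \eqref{curv} on $(\tilde Y,\tilde Z)$ at the point $g\phi$. The terms $\frac12(\theta_y,\theta_z)$ form a Riemann sum for $\omega(Y,Z)$. By \eqref{incr}, each term containing $\varpi$ is $O(4^{-N})$ in $L^2(\mu)$. Therefore
\begin{equation}\label{limit}
dA_N(\tilde Y,\tilde Z)(g\phi)\to\omega(Y,Z)\quad\text{in }L^2(\mu),
\end{equation}
uniformly for $g,Y,Z$ in compact sets.

\smallskip
\emph{Step 3: convergence of $A_N$.} Let $y$ have generation $j$. By \eqref{incr}, $\zeta_y(\tilde Z)$ is linear in the two differences $Z(y)-Z(y^\pm)$, with moderate coefficients. So its $L^2$-norm is at most $Co_j(Z)$.

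Group the terms according to the point $z=y^+$, and call the sum of one group $S_z$. If $z$ has generation $i$, then $S_z$ contains at most one term of each generation $j>i$.

For $i\ge1$, all points occurring in $S_z$ lie in $[z^-,z]$. Thus $S_z$ is a linear function of the differences of $Z$, transformed by $\Ad(\phi_{z^-}^{-1})$. Its coefficients are $\Sigma$-equivariant $\g^*$-valued functions of the variables $\xi_y$, $y\in(z^-,z^+)$. Their expectations are fixed by $\Sigma$, so they vanish. The intervals $(z^-,z^+)$ are disjoint for distinct $z$ of generation $i$. Hence, given $\phi|_{V_{i-1}}$, the corresponding sums $S_z$ are independent and centered. In particular, they are orthogonal.

Applying this to the terms of generations $M<j\le N$, we get
\begin{equation}\label{phase}
\|A_N(\tilde Z)-A_M(\tilde Z)\|\le C\sum_{i\ge0}2^{i/2}\sum_{j>\max(i,M)}o_j(Z)\le C\sum_{j>M}2^{j/2}o_j(Z).
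\end{equation}
So $A_N(\tilde Z)$ converges in $L^2(\mu)$ to a limit $A(Z)$.

The functions $A_N(\tilde Z)(g\phi)$ also converge, uniformly for $g,Z$ in compact sets. Indeed, $\zeta_y$ is invariant under constant loops. So $\zeta_y(\tilde Z)(g\phi)$ differs by $O(4^{-j})$ in $L^2(\mu)$ from the value of $\zeta_y$ at $\phi$ on the vector field of $\Ad(g(y))^{-1}Z$. These errors are summable over $y$. The orthogonality argument applies to the main terms without change.

\smallskip
\emph{Step 4: the representation.} For a piecewise smooth path $\gamma$ in $\cG$ from $1$ to $g$, put $I_\gamma(\phi)=\lim_N\int_{\gamma\cdot\phi}A_N$. Define a unitary operator $U_\gamma$ on $L^2(\mu)$ by
\[
(U_\gamma^{-1}F)(\phi)=e^{ikI_\gamma(\phi)}\Big(\frac{d\mu(g\phi)}{d\mu(\phi)}\Big)^{1/2}F(g\phi).
\]
Then $U_{\gamma_1}U_{\gamma_2}$ is the operator of the path $\gamma_2$ followed by $\gamma_1g_2$, where $g_2$ is the endpoint of $\gamma_2$.

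The group $\cG$ is contractible. By Stokes' theorem and \eqref{limit}, for a closed path $\gamma=\partial D$ the function $I_\gamma$ is the constant $\int_D\omega$, where $\omega$ is extended to a right-invariant form. So the operators $U_\gamma$ define a projective representation of $\cG$.

Along the path $\exp tZ$ we obtain a one-parameter group. For each $t$ it is the strong limit of the analogous groups built from $V_N$. Let $F$ be either $1$ or a smooth compactly supported function of finitely many coordinates. Passing to the limit in the integral equations of those groups, we see that the limit group is continuous and that its generator $J(Z)$ satisfies
\[
J(Z)F=-\big(\tilde Z+\tfrac12s(Z)+ikA(Z)\big)F .
\]
By \eqref{score} and \eqref{phase}, this is linear and continuous in $Z$. This proves (R3) and the continuity in (R1).

Stokes' theorem for the rectangle $(s,t)\mapsto\gamma(s)\exp tZ$ gives
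\[
U_\gamma J(Z)U_\gamma^{-1}=J(\Ad(g)Z)+ik\int_0^1\omega\big(\dot\gamma\gamma^{-1},\Ad(\gamma)Z\big)\,ds .
\]
The right side is $J(\widehat{\Ad}(g)Z)$, so (R2) holds.

Finally, take $v=1$, and let $Z$ be $Y\cos nu$ or $Y\sin nu$. Then $o_j(Z)\le C\min(1,n2^{-j})$. Using \eqref{sigma} with $2^i\le n<2^{i+1}$ in \eqref{score}, we get $\|s(Z)\|^2\le Ca_n$. From \eqref{phase} we get $\|A(Z)\|^2\le Cn$. Moreover $n/a_n\le\sum_m1/a_m$, so $n=O(a_n)$. \hfill$\blacksquare$\\

\noindent{\bf 5.3. The renormalized correlators of Frenkel and Zeitlin.} We use the notation of \cite[Section 4]{fz}. The modules there depend on $\kappa>0$, $p\in\R$, a summable covariance sequence $(\xi_n)$ and renormalization constants $(\mu_n)$. The currents $J^\pm$ are
\[
J^\pm=\tfrac i2(b\,\alpha^\pm+\alpha^\pm a)\pm\kappa\,\partial\alpha^\pm\pm\rho\,\alpha^\pm,\qquad (J^-)^*=-J^+ .
\]
Here $a$ annihilates the cyclic vector, $b=a^*$, and $[a(u),\alpha^\pm(u')]=\mp\delta(u-u')\alpha^\pm(u')$, with $\delta(u)=\sum_ne^{inu}$. The Heisenberg current satisfies $[\rho(u),\rho(u')]=-2i\kappa\,\delta'(u-u')$. This is the sign used in the proof of Proposition 4.2 of \cite{fz}, and the affine relations require it.\\

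\noindent{\bf Proposition 5.1.} {\it The Hermitian forms of Theorems 4.2 and 4.3 of \cite{fz} are indefinite for all values of the parameters for which they are defined.}\\

\noindent{\bf Proof.} The correlator $C(u-u')=\<\alpha^+(u)\alpha^-(u')\>$ is even, continuous and positive definite. So its Fourier coefficients $C_n=C_{-n}$ are nonnegative and summable.

The Gram kernel of the vectors $J^-(u)v_0$ is $-\<J^+(u)J^-(u')\>$. Its graphs contribute as follows.
\begin{itemize}
\item The graphs without solid lines give $-\kappa^2C''+\<\rho(u)\rho(u')\>C$, where $\<\rho(u)\rho(u')\>=p^2+2\kappa\sum_{m>0}me^{im(u-u')}$.
\item The graphs with one solid line give $-i\kappa\delta'$.
\item The loop gives $\frac14\mu_2\delta$.
\item The graph with a dotted line is absent in Theorem 4.2 of \cite{fz} and is discarded in Theorem 4.3.
\end{itemize}
Hence the squared norms of the modes are
\[
\kappa n+\frac{\mu_2}4+(\kappa^2n^2+p^2)\,C_n+2\kappa\sum_{m>0}m\,C_{n-m},\qquad n\in\mathbb{Z}.
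\]
If the correlator is defined, the last sum is finite, and it decreases as $n\to-\infty$. Since $\sum C_n<\infty$, we have $|n|C_n\to0$ along some sequence $n\to-\infty$. Along this sequence the squared norm is $-\kappa|n|+o(|n|)$, which is eventually negative. The cyclic vector has squared norm $1$. \hfill$\blacksquare$

\end{document}
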